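\documentclass[reqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\0}{{\bf 0}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{{\bf E}}
\newcommand{\prob}{{\bf P}}
\newcommand{\ind}{{\mathbf 1}}
\newcommand{\e}{{\mathbf e}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\gap}{gap}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{Infinitely Many Geodesics in First Passage Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study first passage percolation on $\Z^d$, $d\geq2$, with i.i.d.\ weights of
an arbitrary continuous distribution, and prove that a.s.\ continuum many
one-sided geodesics start at the origin. We also prove that infinitely many
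colors can coexist in the associated growth model, with probability as close
to one as we like. Both results come from showing that the limit shape is
differentiable. No moment assumption is made. For i.i.d.\ weights this improves
the four geodesics and four colors obtained by Hoffman \cite{H2} in the plane.
It also extends the recent differentiability theorem of OpenAI \cite{O} from
planar Gamma weights to all continuous weights in all dimensions.
\end{abstract}

\section{Introduction}

\subsection{First passage percolation}

In first passage percolation, which goes back to Hammersley and Welsh
\cite{HW}, each edge $e$ of $\Z^d$ carries a random weight $\omega(e)\geq0$,
and distances are measured by adding weights. Throughout this paper $d\geq 2$
and the weights are i.i.d.\ with a continuous distribution function $F$.
Nothing else is assumed about $F$.

For us a {\bf path} is self-avoiding, while a {\bf walk} may repeat vertices.
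The total weight of either is written $\omega(\pi)$. The {\bf passage time}
$\tau(x,y)$ is the infimum of $\omega(\pi)$ over paths from $x$ to $y$. Almost
surely it is attained by a unique path, the {\bf geodesic} $G(x,y)$. An
{\bf infinite geodesic} is a one-sided infinite path all of whose finite
subpaths are geodesics. On large scales $\tau$ is deterministic.

\begin{theorem}[\cite{CD,K}]\label{shape}
There is a norm $T^*$ on $\R^d$, with the symmetries of $\Z^d$, such that
$(\tau(\0,x)-T^*(x))/|x|\to0$ in probability as $|x|\to\infty$.
\end{theorem}

The unit ball $R$ of $T^*$ is the {\bf limit shape}. The geodesics $G(\0,y)$
form the {\bf tree of infection} $\Gamma(\0)$, whose ends correspond to the
infinite geodesics from $\0$. Newman \cite{N} conjectured that there are
infinitely many ends, and proved this under a curvature hypothesis on $R$.

Without such a hypothesis, two ends were found with positive probability by
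H\"aggstr\"om and Pemantle \cite{HP}, and in greater generality by Garet and
Marchand \cite{GM} and Hoffman \cite{H1}. Hoffman \cite{H2} then showed, for a
class of ergodic weights on $\Z^2$ with $2+\eps$ moments, that there are at
least as many disjoint infinite geodesics as $R$ has sides, hence at least
four. Damron and Hanson \cite{DH} constructed geodesics directed in the faces
of $R$. Four cannot be improved for ergodic weights \cite{BH}, so further
progress has to use independence.

Such progress has been made for particular distributions on $\Z^2$. The shape
is not a polygon for certain distributions with atoms \cite{DHo,AD}, and it has
many sides when the weights are nearly constant \cite{DEP}. Recently OpenAI
\cite{O} proved that the planar shape is differentiable for Gamma weights, and
strictly convex for exponential weights. Together with \cite{H2}, this gives
infinitely many ends for planar Gamma weights. Janjigian, Rassoul-Agha and
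Sepp\"al\"ainen \cite{JRS} adapted the differentiability argument to the planar
corner growth model with general weights under moment conditions, and they
expect similar extensions for first passage percolation. We know of no
continuous distribution for which differentiability, or Newman's conjecture,
had been proved in any dimension $d\geq3$.

\subsection{Spatial growth models}

Place infections of different colors at distinct vertices $x_1,x_2,\dots$. Each
infection needs time $\omega(e)$ to cross the edge $e$, and a vertex keeps the
first color that reaches it. Thus $z$ receives color $i$ if
$$\tau(x_i,z)<\tau(x_j,z)\quad\text{for all } j\neq i.$$
For exponential weights this is Richardson's growth model with several colors.
We say that {\bf coexistence} occurs if every color is received by infinitely
many vertices.

Coexistence of two colors was shown to be possible in \cite{HP,GM,H1}, and of
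four colors in the plane in \cite{H2}. For planar Gamma weights, \cite{H2} and
\cite{O} give any finite number. Damron and Hochman \cite{DHo} constructed
special planar distributions for which infinitely many colors can coexist.

\subsection{Results}

For $\nu\in\R^d\setminus\{\0\}$ let $R_\nu$ be the face of $R$ on which
$\nu\cdot x$ is maximal. An infinite path $(z_k)$ is {\bf directed in} $R_\nu$
if all limit points of $z_k/T^*(z_k)$ lie in $R_\nu$. Our main theorem proves
Newman's conjecture, with the largest possible number of ends.

\begin{theorem}\label{ends}
Let $d\geq2$ and let $F$ be continuous. Almost surely $\Gamma(\0)$ has
continuum many ends. Moreover, for each $\nu\neq\0$ there is a.s.\ an infinite
geodesic from $\0$ directed in $R_\nu$.
\end{theorem}

The corresponding statement for the growth model is the following.

\begin{theorem}\label{coexist}
Let $d\geq2$ and let $F$ be continuous. For every $\eps>0$ there are distinct
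vertices $x_1,x_2,\dots$ such that, with probability at least $1-\eps$, for
every $i$ there is an infinite geodesic from $x_i$ all of whose vertices
receive color $i$.
\end{theorem}

These geodesics are disjoint. Keeping only $x_1,\dots,x_k$, we see that the
restriction on the number of geodesics and of colors in \cite{H2} disappears
for i.i.d.\ weights. Both theorems rest on the regularity of the shape.

\begin{theorem}\label{smooth}
Let $d\geq2$ and let $F$ be continuous. Then $T^*$ is continuously
differentiable on $\R^d\setminus\{\0\}$. In particular $R$ has a unique
supporting hyperplane at each boundary point, and is not a polytope.
\end{theorem}

We do not prove that $R$ is strictly convex, so the faces in
Theorem~\ref{ends} are not known to be single points. We also do not treat
distributions with atoms, for which geodesics need not be unique.

\section{Notation}

We write $|x|$ for the $\ell^1$ norm, $\e_1,\dots,\e_d$ for the unit vectors,
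and $\Lambda_k(x)=x+[-k,k]^d$. The edges of a box are those with both ends in
it. Positive constants $C,c$ may change from line to line, and depend only on
$d$ and $F$ unless we say otherwise. Let $Q(p)=\min\{t:F(t)=p\}$. This function
is positive and strictly increasing on $(0,1)$.

Fix a small $p_0>0$. An edge is {\bf heavy} if its weight exceeds $Q(2p_0)$,
and {\bf open} if its weight is at most $Q(1-p_0)$. A path is {\bf light} if
fewer than half of its edges are heavy. A path with $k$ edges that is not light
has weight at least $ck$. For small $p_0$,
\begin{equation}\label{light}
\prob(\text{some path from $x$ with $k$ edges is light})
\leq(4d)^k(2p_0)^{k/2}\leq e^{-k}.
\end{equation}

Since $\tau$ may have no moments, we regularize it as Cerf and Th\'eret
\cite{CT} do. Let $\tilde x$ be the vertex of the infinite open cluster nearest
to $x$, with ties broken lexicographically, and put
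$\tilde\tau(x,y)=\tau(\tilde x,\tilde y)$. The next two lemmas are standard in
kind. Let $E_k(x)$ be the event that any two connected subsets of
$\Lambda_k(x)$, each with at least $k/10$ vertices, are joined by an open path
in $\Lambda_k(x)$, possibly of length zero.

\begin{lemma}\label{core}
If $p_0$ is small then $\prob(E_k(x)^c)\leq Ce^{-c\sqrt k}$.
\end{lemma}

\begin{proof}
Suppose $A_1$ and $A_2$ are not joined. Let $U$ be the union of the open
clusters of the box that meet $A_1$, and let $V$ be the component of
$\Lambda_k(x)\setminus U$ containing $A_2$. Both $V$ and its complement in the
box are connected, and no edge between them is open. These edges form a
$*$-connected set (see \cite{DP} or \cite[Appendix A]{MR}). By the isoperimetric
inequality in a box there are at least $ck^{(d-1)/d}\geq c\sqrt k$ of them. The
box contains at most $Ck^dC^j$ sets of $j$ edges that are $*$-connected, and
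each has no open edge with probability $p_0^j$. Now sum over $j\geq c\sqrt k$.
\end{proof}

Let $D(x)$ be the least $k\geq100$ such that $E_{k'}(x)$ holds for all
$k'\geq k$, and set
$$\rho(x)=Q(1-p_0)(2D(x)+1)^d.$$
By Lemma~\ref{core}, $\rho(x)$ has all moments and $D(x)=o(|x|)$ a.s.

\begin{lemma}\label{regular}
Almost surely the following hold for all $x$ and $x'$.
\begin{enumerate}
\item[(a)] If $|x-x'|\leq2$ then $\tilde\tau(x,x')\leq\rho(x)$.
\item[(b)] $\tilde\tau(x,x')\leq\tau(x,x')+\rho(x)+\rho(x')$.
\item[(c)] $|\tilde x-x|\leq D(x)$. Every path from $x$ with at least $D(x)$
vertices has, among its first $D(x)$ vertices, a vertex $z$ with $z=\tilde z$
and $\tau(z,\tilde x)\leq\rho(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $E_k(x)$ opposite faces of $\Lambda_k(x)$ are joined by an open path. So the
box has an open cluster with at least $k$ vertices, which we call the core.
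Every connected subset of the box with at least $k/10$ vertices meets the core.
For $k\geq D(x)$ the cores increase with $k$, so they lie in the infinite open
cluster.

Take $k=D(x)$. Any two vertices of the core are within passage time $\rho(x)$.
A path from $x$ meets the core among its first $\lceil k/10\rceil$ vertices, so
$|\tilde x-x|\leq k/10$. If $|x'-x|\leq k/10$ then
$|\widetilde{x'}-x|\leq3k/10$. An infinite open path from $\widetilde{x'}$ then
shows that $\widetilde{x'}$ is in the core. This proves (a) and (c), and also
(b) when $|x-x'|\leq\max(D(x),D(x'))/10$. In the remaining case $G(x,x')$ meets
the cores around both $x$ and $x'$, which gives (b).
\end{proof}

We use four results from the literature.

\begin{theorem}\label{cited}
\begin{enumerate}
\item[(a)] {\rm(Cerf and Th\'eret \cite{CT})} Almost surely
$\tilde\tau(\0,x)=T^*(x)+o(|x|)$ as $|x|\to\infty$.
\item[(b)] {\rm(Ahlberg \cite{A})} For each $\eta>0$ there are $C(\eta)$ and
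$c(\eta)>0$ such that, whenever $|z|\leq k$,
$$\prob(\tau(\0,z)<T^*(z)-\eta k)\leq C(\eta)e^{-c(\eta)k}.$$
\item[(c)] {\rm(Martin \cite{M})} Mark the vertices of $\Z^d$ independently with
probability $p$. The largest number of marks in a connected set of $k$ vertices
containing $\0$ has mean at most $Ckp^{1/d}$.
\item[(d)] {\rm(Boivin and Derriennic \cite{BoD})} Let $B$ be a stationary
random function on $\Z^d\times\Z^d$ with $B(x,y)+B(y,z)=B(x,z)$, whose values
have all moments. Then a.s.\ $B(\0,x)=\varrho\cdot x+o(|x|)$ for a random vector
$\varrho$ with $\E\varrho\cdot x=\E B(\0,x)$.
\end{enumerate}
\end{theorem}

In (d), the nonergodic case follows by ergodic decomposition.

From here until Theorem~\ref{smooth} is proved, $n$ is a large integer and
$y\in\Z^d$ satisfies $y_1=n$ and $|y|\leq2dn$. Statements about large $n$ are
uniform in $y$. We write $\gamma=(\gamma_0,\dots,\gamma_N)=G(\0,y)$. By
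Theorem~\ref{shape} and (\ref{light}), we can fix $C_1$ so that the event
$$\G=\{N\leq C_1n\}$$
has probability tending to one. The {\bf density} of a random set
$X\subset\{0,\dots,N\}$ is
$$\dens X=\frac1n\E\big[|X|;\G\big].$$
It is always at most $C$. Events that are rare in the environment are also rare
along $\gamma$.

\begin{lemma}\label{rare}
Let $k\geq1$. Suppose that each event $A_x$, $x\in\Z^d$, depends only on the
edges of $\Lambda_k(x)$ and has probability at most $p$. Then
$$\dens\{i:A_{\gamma_i}\text{ occurs}\}\leq Ck^dp^{1/d}.$$
\end{lemma}

\begin{proof}
Within a residue class modulo $2k+1$ the events are independent. Apply
Theorem~\ref{cited}(c) to each of the $(2k+1)^d$ classes.
\end{proof}

Apply this to the failures of $E_{k'}$ and sum over $k'\geq k$. For $m\geq1$ and
$k\geq100$ we get
\begin{equation}\label{Dtail}
\dens\{i:D(x)>k\text{ for some }x\in\Lambda_m(\gamma_i)\}
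\leq Cm^{d+1}e^{-c\sqrt k},
\end{equation}
and therefore
\begin{equation}\label{rhosquare}
\E\Big[\sum_{i=0}^N\rho(\gamma_i)^2;\G\Big]\leq Cn.
\end{equation}

Our last piece of notation measures how firmly a path is preferred to its
competitors. Let $\pi=(\pi_0,\dots,\pi_N)$ be a path from $\0$ to $y$, with
edges $e_i=\{\pi_{i-1},\pi_i\}$. For $a<b$ the {\bf interval} $J=[a,b]$ is the
subpath from $\pi_a$ to $\pi_b$. It has $|J|=b-a$ edges. Its {\bf gap} is
$$\gap(J)=\inf_\sigma\omega(\sigma)-\omega(J),$$
where $\sigma$ ranges over paths from $\pi_a$ to $\pi_b$ that share no edge
with $\pi$.

\begin{lemma}\label{gaps}
Suppose that all gaps of $\pi$ are positive. Then every interval $J$ of $\pi$
is the unique geodesic between its ends. Let $\sigma$ be a walk between these
ends with $\omega(\sigma)\leq\omega(J)+g$, and cut $\sigma$ at its visits to
$\pi$. If a piece joins $\pi_a$ and $\pi_b$, $a<b$, and is not an edge of $\pi$,
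then $\gap([a,b])\leq g$.
\end{lemma}

\begin{proof}
Each piece weighs at least as much as the part of $\pi$ between its ends, and
these parts cover $J$. A piece as in the statement shares no edge with $\pi$,
so it exceeds the weight of $[a,b]$ by at least $\gap([a,b])$. Any path other
than $J$ between the ends of $J$ has such a piece.
\end{proof}

Conversely, all gaps of $\gamma$ are a.s.\ positive, since by (\ref{light}) the
infimum over $\sigma$ is attained when it is finite. We may therefore define
the event $\{\gamma=\pi\}$, for every configuration, to mean that all gaps of
$\pi$ are positive. Note that if we change weights only on $\pi$, then
$\gap(J)$ decreases by exactly the increase in $\omega(J)$. In particular,
{\em lowering weights on $\pi$ preserves the event $\{\gamma=\pi\}$.}

\section{Outline}

Theorems~\ref{ends} and \ref{coexist} follow from Theorem~\ref{smooth} by the
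Busemann function method of \cite{H2}, in the form given to it in \cite{DH}.
The new work is the proof of Theorem~\ref{smooth}. It is different from the
proof in \cite{O}, which counts crossings of thin planar strips.

Cut $\Z^d$ along a hyperplane and slide one half by a unit vector $v$. The
weights are still i.i.d., but $y$ has moved to $y+v$. A slide by $-v$ undoes
this, so the mean costs of the two slides nearly cancel. If the costs of many
well separated slides could be added, we would get
$$T^*(w+\theta v)+T^*(w-\theta v)\leq2T^*(w)+o(\theta),$$
which rules out a corner at $w$. Bakhtin and Dow \cite{BD} have used shears and
related deformations to prove differentiability in continuous space. On the
lattice a slide changes the weight of every path by order one, and the costs
add only if the geodesic responds locally. So we must show that little of
$\gamma$ lies in long intervals of bounded gap. This is
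Proposition~\ref{local}, the main step of the paper.

To prove it we modify weights along the geodesic, a technique familiar from
\cite{BK} and \cite{DEP}. Lowering a few weights shows that the frequencies of
bounded gaps are summable over dyadic scales (Lemma~\ref{summable}). This alone
is not enough, since it allows a competitor at the scale of $\gamma$ itself.

To exclude such a competitor, consider the likelihood $f$ that a stretch of $m$
edges lies on $\gamma$, given the weights around it. If a long competitor is
nearly as fast as $\gamma$, then raising the weights on the stretch reduces $f$
by a definite factor. But $\log f$ is monotone, and because $\Z^d$ has
polynomial growth it typically stays in a range of size $O(\log m)$. We combine
this with the classical fact that a bounded monotone function of $K$ fair bits
has average influence $O(K^{-1/2})$. The bits come from exchanging weights
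between our stretch and a later one, which a competitor bypassing both
stretches does not notice. Exchanges can be obstructed by detours on scales
within a power of $\log m$ of $m$, and we need these to have frequency
$o(1/\log m)$. Summability provides such an $m$, because $\sum1/(s\log s)$
diverges.

\section{Proofs}

Fix $g>0$. For $s\geq0$ let $X_s^+$ be the set of $i$ such that $e_i$ lies in an
interval $[a,b]$ of $\gamma$ with gap at most $g$ and
$2^s\leq b-i<2^{s+1}$. Define $X_s^-$ in the same way, with $i-1-a$ in place of
$b-i$.

\begin{lemma}\label{summable}
There is $C(g)$ such that, for every $s_1$ and all large $n$,
$$\sum_{s\leq s_1}\big(\dens X_s^++\dens X_s^-\big)\leq C(g).$$
\end{lemma}

\begin{proof}
We treat $X_s^+$, as $X_s^-$ is its mirror image. Choose an integer $q$ with
$q(Q(2p_0)-Q(p_0))>g$. The scales with $2^s<2q$ contribute at most $C(g)$, and
the indices $i>N-2^{s_1+2}$ contribute $o(1)$. We discard both.

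Fix $\pi$ and $i$. Let $b_i$ be the largest right end of an interval that
contains $e_i$ and has gap at most $g$, if there is one. Let $W_s$ be the
interval $[i+2^{s+1},i+2^{s+2}]$, and let $U$ be a set of $q$ of its edges.
Suppose that $\gamma=\pi$, that $i\in X_s^+$, and that all edges of $U$ are
heavy. Replace their weights by any values in $[0,Q(p_0)]$. We still have
$\gamma=\pi$. The interval witnessing $i\in X_s^+$ keeps its gap, while every
interval containing $W_s$ now has gap greater than $g$. So now
$2^s\leq b_i-i<2^{s+2}$. Conditioning on the weights off $U$ gives
$$\prob(\gamma=\pi,\ i\in X_s^+,\ U\text{ is heavy})
\leq p_0^{-q}\,\prob(\gamma=\pi,\ 2^s\leq b_i-i<2^{s+2}).$$
If $W_s$ is not light, a uniformly chosen $U$ is heavy with probability at
least $4^{-q}$. Averaging over $U$ and summing over $s$, we obtain
$$\sum_s\prob(\gamma=\pi,\ i\in X_s^+,\ W_s\text{ is not light})
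\leq2(4/p_0)^q\,\prob(\gamma=\pi).$$
Sum this over $i$ and over $\pi$ with at most $C_1n$ edges. It remains to count
the $i$ for which $W_s$ is light. By (\ref{light}) and Lemma~\ref{rare} they
have density at most $C2^{sd}\exp(-2^{s+1}/d)$, which is summable in $s$.
\end{proof}

To an integer $s\geq3$ we attach the parameters
\begin{equation}\label{params}
L=2^s,\qquad K=s^3,\qquad m=KL,\qquad r=s^{3d+1}m.
\end{equation}
Let $O_s(g)$ be the set of $i$ such that $e_i$ lies in an interval $[a,b]$ with
more than $L$ edges, gap at most $g$, and $\min(b-i,\,i-1-a)\leq r$.

\begin{lemma}\label{scale}
Given $g,\eps'>0$ and $s_0\geq3$, there is $s_1$ such that, for all large $n$
and every $y$, some $s\in[s_0,s_1]$ satisfies $\dens O_s(g)\leq\eps'/s$.
\end{lemma}

\begin{proof}
Suppose $i\in O_s(g)$ with $b-i\leq r$. If $b-i\geq L/4$, then $i\in X_j^+$ for
some $j$ with $s-2\leq j\leq\log_2r$. Otherwise $i-L/4\in X^+_{s-2}$. The case
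$i-1-a\leq r$ is symmetric. Hence
$$\dens O_s(g)\leq2\sum_{s-2\leq j\leq s+C\log s}
\big(\dens X_j^++\dens X_j^-\big).$$
For each $j$, the sum of $1/\log s$ over the $s$ for which $j$ appears on the
right is at most $C$. By Lemma~\ref{summable}, for any $s_1$ and large $n$,
$$\sum_{s=s_0}^{s_1}\frac{\dens O_s(g)}{\log s}\leq C\cdot C(g).$$
Choose $s_1$ so that $\sum_{s=s_0}^{s_1}\eps'/(s\log s)$ exceeds the right side.
\end{proof}

Next comes the bound on influences, in a form that tolerates a conditioning.
Let $\sigma_1,\dots,\sigma_K$ be measure preserving involutions, and let $\D$ be
an event. Let $\xi_1,\dots,\xi_K$ take values in $\{-1,0,1\}$, with
$$\xi_k\circ\sigma_k=-\xi_k,\qquad\xi_l\circ\sigma_k=\xi_l\quad(l\neq k).$$
Suppose that $\omega\in\D$ and $\xi_k(\omega)\neq0$. We call $k$ {\bf movable} if
$\sigma_k\omega\in\D$, and {\bf blocked} if not. Let $Z$ be the number of
blocked $k$.

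\begin{lemma}\label{cube}
Suppose that $|\psi|\leq H$, and that $\xi_k(\psi\circ\sigma_k-\psi)\geq0$
whenever $k$ is movable. Then
$$\sum_{k=1}^K\E\big[|\psi\circ\sigma_k-\psi|;\ k\text{ movable}\big]
\leq6H\Big(\sqrt K\,\prob(\D)+\E[Z;\D]\Big).$$
\end{lemma}

\begin{proof}
Put $Y=\sum_k\xi_k$ and $W=\sqrt K\,\prob(\D)+\E[Z;\D]$. The event that $k$ is
movable is invariant under $\sigma_k$. So for bounded $\phi$,
$$\E[Y\phi;\D]=\frac12\sum_k\E[\xi_k(\phi-\phi\circ\sigma_k);\ k\text{ movable}]
+\sum_k\E[\xi_k\phi;\ k\text{ blocked}].$$
First take $\phi=\max(-1,\min(1,Y/\sqrt K))$. Then
$|\phi-\phi\circ\sigma_k|\leq2/\sqrt K$, so the right side is at most $W$. Since
$|Y|\leq Y\phi+\sqrt K$, we get $\E[|Y|;\D]\leq2W$. Now take $\phi=-\psi$. The
first sum on the right is the one we wish to bound, and half of it is at most
$H\,\E[|Y|+Z;\D]\leq3HW$.
\end{proof}

\begin{prop}\label{local}
For all $g,\eps>0$ there is $M$ such that, for all large $n$,
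$$\dens\{i:e_i\text{ lies in an interval $J$ of $\gamma$ with }
|J|\geq M\text{ and }\gap(J)\leq g\}\leq\eps.$$
\end{prop}

\begin{proof}
It suffices to obtain the bound $C\eps$, for $\eps<1$. By Lemma~\ref{rare},
choose $p<1/3$ so that
\begin{equation}\label{lowedges}
\dens\{i:\omega(e_i)\leq Q(3p)\}\leq\eps.
\end{equation}
Put $\alpha=\eps p^2$, and choose an integer $q\geq1$ with $q(Q(2p)-Q(p))>g$.
Then take $\eps'$ small and $s_0$ large, in that order. Lemma~\ref{scale} gives
$s_1$ and, for each large $n$ and each $y$, an $s\in[s_0,s_1]$ with
\begin{equation}\label{fewblocks}
\dens O_s(Q(3p))\leq\eps'/s.
\end{equation}
Let $L,K,m,r$ be as in (\ref{params}).

Call $i$ {\bf unstable} if $[i,i+m]$ is contained in an interval of gap at most
$g$. Every edge of an interval $J$ with $|J|\geq2m$ is the first or the last
edge of some $[i,i+m]\subset J$. So it is enough to show that the unstable
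indices have density at most $C\eps$. We can then take $M=2s_1^32^{s_1}$.

\medskip\noindent{\em Step 1: the likelihood of a stretch.}
For $z\in\Lambda_m(\0)$ and a configuration $\zeta$ on the edges of
$\Lambda_m(\0)$, define
$$f(z,\zeta)=\frac1n\sum_{x\in\Z^d}\prob_{x,\zeta}
\big(\G,\ \gamma_i=x\text{ and }\gamma_{i+m}=x+z\text{ for some }i\big).$$
Under $\prob_{x,\zeta}$ the weights in $\Lambda_m(x)$ are the translate of
$\zeta$, and the other weights are i.i.d. Define $f_0\leq f$ in the same way,
with the added requirement that $i$ is not unstable.

For $i\leq N-m$ let $z_i=\gamma_{i+m}-\gamma_i$, and let $\zeta_i$ be the
configuration in $\Lambda_m(\gamma_i)$, translated to the origin. For every
measurable set $A$ of pairs,
$$\dens\{i:(z_i,\zeta_i)\in A\}=\sum_z\int\ind_A\,f\,d\prob(\zeta).$$
In particular $\sum_z\int f\,d\prob\leq C$. Similarly,
\begin{equation}\label{unstable}
\dens\{i\text{ unstable}\}=\sum_z\int(f-f_0)\,d\prob
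\leq C\eps+\dens\{i:f_0<e^{-\eps}f\}.
\end{equation}
Here and below, $f$ and $f_0$ inside a density are evaluated at $(z_i,\zeta_i)$.

Put $\beta=d(d+1)$. The indices with $f<m^{-\beta}$ have density at most
$(2m+1)^dm^{-\beta}$. By Markov's inequality,
$\prob(\max_zf(z,\zeta)>m^\beta)\leq Cm^{-\beta}$. So by Lemma~\ref{rare}, the
indices with $f>m^\beta$ have density at most $Cm^{d-\beta/d}$. Thus
\begin{equation}\label{range}
\dens\{i:|\log f|>\beta\log m\}\leq C/m.
\end{equation}

We also need a monotonicity property. Suppose that $\omega$ and $\omega'$ both
satisfy $\gamma=\pi$. Suppose that in $\Lambda_m(\pi_i)$ they differ only on the
edges of $[i,i+m]$, where $\omega'\geq\omega$. Let $\zeta$ and $\zeta'$ be the
two box configurations, and let $z=\pi_{i+m}-\pi_i$. We claim that
\begin{equation}\label{monotone}
\begin{split}
&f(z,\zeta')\leq f(z,\zeta),\quad\text{and}\\
&f(z,\zeta')\leq f_0(z,\zeta)\quad\text{if the total increase exceeds }g.
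\end{split}
\end{equation}
To see this, fix $x$ and weights outside $\Lambda_m(x)$ for which the event
defining $f(z,\zeta')$ occurs. The part of the geodesic from $x$ to $x+z$ has
$m$ edges, so it stays in $\Lambda_m(x)$. By the uniqueness in
Lemma~\ref{gaps}, it is the translate of the interval $[i,i+m]$ of $\pi$.
Replacing $\zeta'$ by $\zeta$ therefore only lowers weights on this part. The
geodesic is unchanged, and the gap of every interval containing this part grows
by the total amount of the change. This proves (\ref{monotone}).

\medskip\noindent{\em Step 2: a later stretch outside the box.}
Call $i$ {\bf separated} if $i+r+m\leq N$ and $\gamma_j\notin\Lambda_m(\gamma_i)$
for all $j\in[i+r,i+r+m]$. This is a property of the path alone.

Suppose that some such $\gamma_j$ lies in $\Lambda_m(\gamma_i)$, and that
$D\leq s^3$ throughout this box. By parts (a) and (c) of Lemma~\ref{regular},
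there are $i'\in[i,i+s^3]$ and $j'\in[j-s^3,j]$ with
$$\tau(\gamma_{i'},\gamma_{j'})\leq Cms^{3d}=Cr/s.$$
For large $s$ this forces the interval $[i+s^3,i+r-s^3]$ to be light. By
(\ref{Dtail}), (\ref{light}) and Lemma~\ref{rare}, the indices that are not
separated therefore have density at most
$$Cm^{d+1}e^{-cs^{3/2}}+Cr^de^{-cr}+C(r+m)/n.$$
This is at most $\eps$ if $s_0$ is large and then $n$ is large.

For a function $\Phi$ of $(\omega,\pi,i)$ we write
$$\langle\Phi\rangle=\frac1n\sum_{\pi,i}\E[\Phi;\gamma=\pi],$$
where $\pi$ runs over paths from $\0$ to $y$ with at most $C_1n$ edges and $i$
runs over the separated indices of $\pi$.

\medskip\noindent{\em Step 3: exchanging weights.}
Fix such $\pi$ and $i$, and let $\D=\{\gamma=\pi\}$. For $1\leq k\leq K$ put
$$a_k=e_{i+kL},\qquad b_k=e_{i+r+kL},$$
and let $\sigma_k$ exchange the weights of $a_k$ and $b_k$. An interval with at
most $L$ edges contains at most one of these $2K$ edges.

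Call $k$ {\bf safe} if every interval with at most $L$ edges that contains
$a_k$ or $b_k$ has positive gap when that edge is given weight $Q(3p)$. Safety
does not depend on the weights of the $2K$ edges. Set $\xi_k=-1$ if $k$ is safe
and
$$\omega(a_k)\leq Q(p),\qquad Q(2p)<\omega(b_k)\leq Q(3p).$$
Set $\xi_k=1$ if the same holds with $a_k$ and $b_k$ interchanged, and $\xi_k=0$
otherwise.

Let $H=\beta\log m+1$, so that $H\leq Cs$. Let $\psi(\omega)$ be
$\log f(\pi_{i+m}-\pi_i,\zeta)$ truncated to $[-H,H]$, where $\zeta$ is the
configuration of $\omega$ in $\Lambda_m(\pi_i)$. No $b_k$ is an edge of this
box. So (\ref{monotone}) shows that the hypotheses of Lemma~\ref{cube} hold.

The exchange $\sigma_k$ does not alter the gap of an interval containing both
or neither of $a_k,b_k$. If $k$ is blocked, then some interval containing
exactly one of them has gap at most $Q(3p)$. By safety it has more than $L$
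edges. Thus $i+kL$ or $i+r+kL$ belongs to $O_s(Q(3p))$, and (\ref{fewblocks})
gives $\langle Z\rangle\leq2K\eps'/s$. Sum Lemma~\ref{cube} over $\pi$ and $i$.
Since $K^{-1/2}=s^{-3/2}\leq\eps'/s$ for large $s_0$, we find that
\begin{equation}\label{influence}
\frac1K\Big\langle Z+\sum_k|\psi\circ\sigma_k-\psi|\,
\ind_{\{k\text{ movable}\}}\Big\rangle\leq C\eps'.
\end{equation}

\medskip\noindent{\em Step 4: many exchanges raise the stretch.}
Let $V$ be the number of $k$ with $\xi_k=-1$. Call $k$ {\bf high} if both
$\omega(a_k)$ and $\omega(b_k)$ exceed $Q(3p)$. On $\D$ a high $k$ is safe.
Lowering its two weights into the ranges that define $\xi_k=-1$ preserves $\D$
and increases $V$ by one. Hence
$$\prob(\D,\ k\text{ high},\ V\leq\alpha K)
\leq p^{-2}\,\prob(\D,\ \xi_k=-1,\ V\leq\alpha K+1).$$
Summed over $k$, the right side is at most
$p^{-2}(\alpha K+1)\prob(\D)\leq2\eps K\prob(\D)$, once $K\geq1/\alpha$. By
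(\ref{lowedges}), $\langle\ind_{\{k\text{ not high}\}}\rangle\leq2\eps$ for each
$k$. Adding these estimates and dividing by $K$, we get
\begin{equation}\label{many}
\langle\ind_{\{V\leq\alpha K\}}\rangle\leq C\eps.
\end{equation}

\medskip\noindent{\em Step 5: a chain of exchanges.}
Let $k_1,\dots,k_q$ be independent and uniform on $\{1,\dots,K\}$. Put
$\omega^0=\omega$ and $\omega^j=\sigma_{k_j}\omega^{j-1}$. Say that move $j$
{\bf fails} if, in $\omega^{j-1}$, either $k_j$ is blocked, or it is movable and
$|\psi(\omega^j)-\psi(\omega^{j-1})|>\eps/q$. The configuration $\omega^{j-1}$
has law $\prob$ and is independent of $k_j$. So (\ref{influence}) and Markov's
inequality give
\begin{equation}\label{fails}
\frac1n\sum_{\pi,i}\prob(\text{some move fails})\leq Cq^2\eps'/\eps.
\end{equation}

Suppose that $\omega\in\D$, $V>\alpha K$ and $|\log f|\leq\beta\log m$. If
$K\geq2q/\alpha$, then with probability at least $(\alpha/2)^q$ the $k_j$ are
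distinct and all satisfy $\xi_{k_j}(\omega)=-1$. If in addition no move fails,
then $\omega^q\in\D$, the weight of $[i,i+m]$ has increased by more than $g$,
and $\psi(\omega^q)\geq\psi(\omega)-\eps>-H$. By (\ref{monotone}) this implies
$f_0\geq e^{-\eps}f$ at $\omega$.

So if $f_0<e^{-\eps}f$ at such an $\omega$, then some move fails with
conditional probability at least $(\alpha/2)^q$. Combining this with Step 2,
(\ref{range}), (\ref{many}) and (\ref{fails}), we obtain
$$\dens\{i:f_0<e^{-\eps}f\}\leq C\eps+C/m+C(2/\alpha)^qq^2\eps'/\eps.$$
This is at most $C\eps$ when $\eps'$ is small and $s_0$ is large. By
(\ref{unstable}) the proof is complete.
\end{proof}

We turn to hyperplanes. An edge $\{x,x+\e_1\}$ with $x_1=t$ is said to
{\bf cross level $t$}. Let $N_t$ be the number of edges of $\gamma$ that do so.
Fix integers $\kappa$ and $L$, no longer tied to (\ref{params}). An interval $J$
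of $\gamma$ is {\bf loose} if its ends are joined by a walk of weight at most
$\omega(J)+2\kappa^2$ that visits at most $\kappa$ interior vertices of $J$. We
call $t\in\{0,\dots,n-1\}$ {\bf calm} for $(\omega,y)$ if $\G$ holds and
\begin{enumerate}
\item $N_t\leq\kappa$,
\item every edge sharing a vertex with an edge of $\gamma$ that crosses level
$t$ has weight at most $\kappa$, and
\item no loose interval $J=[a,b]$ has $|J|\geq L$ and
$|\gamma_a\cdot\e_1-t|\leq3|J|$.
\end{enumerate}

\begin{lemma}\label{calm}
For every $\eps>0$ there are $\kappa$ and $L$ such that, for all large $n$, the
expected number of levels that are not calm is at most $\eps n$.
\end{lemma}

\begin{proof}
The complement of $\G$ contributes $o(n)$. On $\G$, condition 1 fails for at
most $C_1n/\kappa$ levels. By Lemma~\ref{rare}, condition 2 fails on average for
at most $C(1-F(\kappa))^{1/d}n$ levels. Fix $\kappa$ so that these two bounds
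total at most $\eps n/3$.

Apply Proposition~\ref{local} with $g=2\kappa^2$ to get $M\geq2$ such that the
set $X$ appearing there has density at most $\eps/100$. Put $L=2(\kappa+1)M$.
Let $J$ be loose with $|J|\geq L$. The vertices visited by the walk cut $J$ into
at most $\kappa+1$ subintervals. Each subinterval with at least two edges is
jumped over by a single piece of the walk, so by Lemma~\ref{gaps} it lies in an
interval of gap at most $g$. Hence all but $(\kappa+1)M$ edges of $J$, and so at
least half of them, have their index in $X$.

To each such $J=[a,b]$ associate the segment of $\R$ with center
$\gamma_a\cdot\e_1$ and radius $3|J|$. By the Vitali covering lemma there are
disjoint segments in this family whose threefold dilates cover all the others.
The corresponding intervals $J$ are disjoint. So condition 3 fails for at most
$\sum19|J|\leq38|X|$ levels.
\end{proof}

The levels that are not calm might carry many crossings. The next lemma rules
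this out in the directions we need.

\begin{lemma}\label{crossings}
Let $u$ be an extreme point of $R$ with $u_1=\max_j|u_j|$, and let $w=u/u_1$.
For every $\eps>0$ there is $\kappa'$ such that, for all large $n$ and
$|y-nw|\leq\sqrt n$,
$$\E\Big[\sum_tN_t\ind_{\{N_t>\kappa'\}};\G\Big]\leq\eps n.$$
\end{lemma}

\begin{proof}
We first claim that for each $\eps_1>0$ there is $\delta\in(0,\eps_1)$ such that
\begin{equation}\label{extreme}
z_1=0,\quad T^*(z)\leq\theta+\delta,\quad T^*(w-z)\leq T^*(w)-\theta+\delta
\quad\Longrightarrow\quad\theta<\eps_1.
\end{equation}
If not, compactness gives a solution with $\delta=0$ and $\theta>0$. As
$z\neq w$, we have $\theta<T^*(w)$. Then $u$ is a proper convex combination of
the points $z/\theta$ and $(w-z)/(T^*(w)-\theta)$ of $R$. The first of these is
not $u$, which contradicts extremality.

Call an interval flat if its ends have the same first coordinate. If
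$N_t>\kappa'$, then every edge of $\gamma$ crossing level $t$ lies in a flat
interval with at least $\kappa'/2$ edges. Among all such intervals choose an
edge-disjoint family $\mathcal J$ covering at least a third of their union. Let
$\Sigma$, $\theta$ and $z$ be the total number of edges, the total weight and
the total displacement of the intervals in $\mathcal J$. Then $z_1=0$, and the
sum in the lemma is at most $3\Sigma$.

Let $\eta>0$, and cut $\gamma$ into blocks of $k$ edges. Call a block irregular
if it is light, or if its weight is less than $T^*$ of its displacement minus
$\eta k$. Let $I$ be the number of edges in irregular blocks. By (\ref{light}),
Theorem~\ref{cited}(b) and Lemma~\ref{rare}, we can fix $k$ so that
$\E[I;\G]\leq\eta n$. Take $\kappa'\geq k/\eta$. On $\G$, the ends of the
intervals in $\mathcal J$ split at most $4C_1n/\kappa'$ blocks. Now sum over the
unsplit regular blocks, inside and outside $\mathcal J$, and use the triangle
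inequality for $T^*$. With $\mathcal E=C(\eta n+I)$, we get for large $n$
$$T^*(z)\leq\theta+\mathcal E,\qquad
T^*(y-z)\leq\tau(\0,y)-\theta+\mathcal E,\qquad
c\Sigma\leq\theta+\mathcal E.$$
By Theorem~\ref{shape} and Markov's inequality, the hypotheses of
(\ref{extreme}) hold for $z/n$ and $\theta/n$, and $\mathcal E\leq\delta n$,
outside an event of probability $C\eta/\delta+o(1)$. Outside that event
$\Sigma\leq C\eps_1n$, and on $\G$ we always have $\Sigma\leq C_1n$. Choose
$\eps_1$ small and then $\eta$ small.
\end{proof}

We now define the slides. Let $v=\pm\e_j$ with $j\geq2$, and let
$S\subset\{0,\dots,n-1\}$. Form the graph $\Z^d_S$ by replacing each edge
$\{x,x+\e_1\}$ with $x_1\in S$ by the diagonal edge $\{x,x+\e_1-v\}$, carrying
the same weight. The map
$$x\longmapsto x+|\{t\in S:t<x_1\}|\,v$$
is an isomorphism from $\Z^d_S$ to $\Z^d$. It preserves first coordinates, fixes
$\0$, and sends $y$ to $y+|S|v$. We use it to define $\tau_S$, $\tilde\tau_S$
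and $\rho_S$ on $\Z^d_S$.

For $S=\{t\}$, let $\gamma^t$ be the geodesic from $\0$ to $y$ in $\Z^d_S$. Let
$\omega^{t,v}$ be the configuration on $\Z^d$ obtained through the isomorphism.
It agrees with $\omega$ on edges that meet $\{x_1\leq t\}$, and equals
$\omega(e-v)$ on every other edge $e$. So it has law $\prob$, and
$(\omega^{t,v})^{t,-v}=\omega$.

Call $t$ {\bf good} if it is calm both for $(\omega,y)$ and for
$(\omega^{t,v},y+v)$. Put
$$\Delta_t=\tau_{\{t\}}(\0,y)-\tau(\0,y),\qquad
\Theta(y,v)=\frac1n\sum_{t=0}^{n-1}\E[\Delta_t;\ t\text{ good}].$$

\begin{lemma}\label{slide}
Almost surely, if $t$ is good then $|\Delta_t|\leq\kappa^2$, and every edge in
exactly one of $\gamma$ and $\gamma^t$ lies in the slab $|x_1-t|\leq2L$.
Moreover,
\begin{equation}\label{antisym}
|\Theta(y,v)|\leq\kappa^2\quad\text{and}\quad\Theta(y+v,-v)=-\Theta(y,v).
\end{equation}
\end{lemma}

\begin{proof}
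The edge $\{x,x+\e_1\}$ and its diagonal replacement can be substituted for one
another, at the price of one extra edge $\{x+\e_1,x+\e_1-v\}$. By conditions 1
and 2, any subpath of $\gamma$ or of $\gamma^t$ can thus be turned into a walk
in the other graph with the same ends, at most $\kappa$ new vertices, and at
most $\kappa^2$ extra weight. In particular $|\Delta_t|\leq\kappa^2$.

Cut $\gamma^t$ at its visits to $\gamma$. Let $\sigma$ be a piece that is not an
edge of $\gamma$, and let $J$ be the interval of $\gamma$ with the same ends.
Every edge in exactly one of $\gamma$ and $\gamma^t$ belongs to some such
$\sigma$ or $J$. The paths $\sigma$ and $J$ meet only at their ends, and each is
a geodesic in its own graph. Hence $|\omega(\sigma)-\omega(J)|\leq\kappa^2$. It
follows that $J$ is loose for $\gamma$ and that $\sigma$ is loose for
$\gamma^t$.

If neither $\sigma$ nor $J$ crossed level $t$, both would be paths in both
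graphs. They would then have equal weight, which has probability zero. So if the
longer of the two has $k$ edges, both lie in the slab $|x_1-t|\leq2k$.
Condition 3, applied to the longer one, gives $k<L$.

Finally, the measure preserving map $\omega\mapsto\omega^{t,v}$ carries the
event that $t$ is good for $(y,v)$ to the event that $t$ is good for $(y+v,-v)$,
and it changes the sign of $\Delta_t$. This gives (\ref{antisym}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
A differentiable convex function is continuously differentiable, so it is
enough to prove uniqueness of supporting functionals. Suppose that distinct
vectors $h$ and $h'$ satisfy $h\cdot x\leq T^*(x)$ and $h'\cdot x\leq T^*(x)$
for all $x$, with equality in both at some point of $\partial R$. The set
$\{x\in R:h\cdot x=h'\cdot x=1\}$ is a nonempty compact face of $R$, so it
contains an extreme point $u$ of $R$. By symmetry we may assume that
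$u_1=\max_j|u_j|$. Put $w=u/u_1$. Since $(h-h')\cdot u=0$, there is $j\geq2$
with $(h-h')\cdot\e_j\neq0$. Writing $\partial_v$ for the one-sided derivative
in direction $v$, we have
\begin{equation}\label{corner}
\partial_{\e_j}T^*(w)+\partial_{-\e_j}T^*(w)\geq|(h-h')\cdot\e_j|>0.
\end{equation}

Let $\eps\in(0,1)$ and $v=\pm\e_j$, and consider $y$ with $|y-nw|\leq\sqrt n$.
Take $\kappa'$ from Lemma~\ref{crossings}. Then take $\kappa$ and $L$ from
Lemma~\ref{calm}, applied with $\eps/\kappa'$. The expected number of levels in
$\{0,\dots,n-1\}$ that are not good is at most $2\eps n/\kappa'$. Call an edge
of $\gamma$ {\bf broken} if it crosses such a level. Then
\begin{equation}\label{broken}
\E[\text{number of broken edges};\G]\leq3\eps n.
\end{equation}

Put $\ell=10L$, and split $\{0,\dots,n-1\}$ into its $\ell$ residue classes
modulo $\ell$. Fix a class $S$. For good $t\in S$, the symmetric differences
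$\gamma\triangle\gamma^t$ have even degree at every vertex. By
Lemma~\ref{slide} they lie in disjoint slabs, none of which meets another level
of $S$. Add all of them to $\gamma$ modulo two. The resulting set of edges has
total weight
$$\tau(\0,y)+\sum_{t\in S\text{ good}}\Delta_t.$$
Its only vertices of odd degree are $\0$ and $y$, so it contains a path between
them. All edges of this path belong to $\Z^d_S$, except for broken edges
crossing levels of $S$.

Cut the path at these edges. In $\Z^d_S$, apply Lemma~\ref{regular}(b) to each
remaining subpath and Lemma~\ref{regular}(a) to the two ends of each removed
edge. The triangle inequality for $\tilde\tau_S$ gives
\begin{multline*}
\tilde\tau_S(\0,y)\leq\tau(\0,y)+\sum_{t\in S\text{ good}}\Delta_t
+\rho_S(\0)+\rho_S(y)\\
+\sum_{\substack{\{x,x+\e_1\}\text{ broken}\\ x_1\in S}}
\big(2\rho_S(x)+\rho_S(x+\e_1)\big).
\end{multline*}
Summing over the classes, we obtain
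\begin{equation}\label{summed}
\sum_S\big(\tilde\tau_S(\0,y)-\tau(\0,y)\big)
\leq\sum_{t\text{ good}}\Delta_t+\Xi,
\end{equation}
where $\Xi$ collects the terms involving $\rho_S$.

The events $E_k(x)$ and $E_k(x+\e_1)$ for the graph $\Z^d_S$ depend only on the
original weights in $\Lambda_{2k+3}(x)$. So the proof of (\ref{rhosquare})
applies to $2\rho_S(x)+\rho_S(x+\e_1)$, where $S$ is the class of $x_1$, with a
constant that does not depend on $\ell$. By the Cauchy--Schwarz inequality and
(\ref{broken}),
$$\E[\Xi;\G]\leq C\sqrt\eps\,n+C\ell.$$

Now $\tilde\tau_S(\0,y)$ has the law of $\tilde\tau(\0,y+|S|v)$, and
$|S|/n\to1/\ell$. By Theorems~\ref{shape} and \ref{cited}(a), the left side of
(\ref{summed}) divided by $n$ converges in probability to
$$\ell\big(T^*(w+v/\ell)-T^*(w)\big)\geq\partial_vT^*(w).$$
Integrate (\ref{summed}) over the part of $\G$ on which the left side is at
least $n(\partial_vT^*(w)-\eps)$. This event has probability tending to one, and
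$|\sum_{t\text{ good}}\Delta_t|\leq\kappa^2n$. So for large $n$,
$$\partial_vT^*(w)\leq\Theta(y,v)+C\sqrt\eps.$$
Add these inequalities for $v=\e_j$ and $v=-\e_j$. By (\ref{antisym}),
$$\partial_{\e_j}T^*(w)+\partial_{-\e_j}T^*(w)
\leq\Theta(y,\e_j)-\Theta(y-\e_j,\e_j)+C\sqrt\eps.$$
Average over $y=\lfloor nw\rfloor+k\e_j$ for $1\leq k\leq k_0$, where
$k_0\geq\kappa^2/\eps$ is fixed. The differences telescope, and their average
is at most $2\eps$. As $\eps$ is arbitrary, this contradicts (\ref{corner}).
\end{proof}

It remains to produce geodesics. The next lemma is the construction of Damron
and Hanson \cite{DH}, which builds on the averaging in \cite{H2}. We include a
proof because we have no moment assumption. For $\nu\neq\0$ let
$h_\nu=\nu/\max_{x\in R}\nu\cdot x$.

\begin{lemma}\label{busemann}
Let $h=h_\nu$. On an extension of the probability space there is a random
function $B$ on $\Z^d\times\Z^d$, jointly stationary with $\omega$, such that
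a.s.
\begin{enumerate}
\item[(a)] $B(x,x')+B(x',x'')=B(x,x'')$ and $|B(x,x')|\leq\tau(x,x')$,
\item[(b)] from every $x$ there is an infinite geodesic all of whose vertices
$z$ satisfy $B(x,z)=\tau(x,z)$, and
\item[(c)] $B(\tilde\0,\tilde x)=h\cdot x+o(|x|)$ as $|x|\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in\R$ let $H_s=\{\tilde z:h\cdot z\geq s\}$, and put
$$B_s(x,x')=\tau(x,H_s)-\tau(x',H_s).$$
This function satisfies (a). Choose $s$ uniformly from $[0,s_*]$, and consider
the joint law of $\omega$, $\tau$, $(\tilde x)_{x\in\Z^d}$ and $B_s$. These laws
are tight, so we may take a weak limit along a sequence $s_*\to\infty$. The
first three components keep their joint law, and we call the fourth $B$.
Property (a) passes to the limit. A translation by $x$ only shifts $s$ by
$h\cdot x$, so the limit is stationary.

Every vertex $z$ on a geodesic from $x$ to $H_s$ satisfies $B_s(x,z)=\tau(x,z)$.
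Since $|\tilde z-z|=o(|z|)$, the sets $H_s$ leave every finite set as
$s\to\infty$. For each $k$, the event that $B(x,z)=\tau(x,z)$ for some $z$ with
$|z-x|=k$ is closed, so it has probability one in the limit. By (a), the same
equality then holds at every vertex of $G(x,z)$. Compactness gives (b).

By Lemma~\ref{regular}(a), $B(\tilde\0,\tilde x)$ has all moments.
Theorem~\ref{cited}(d) gives a random vector $\varrho$ with
$B(\tilde\0,\tilde x)=\varrho\cdot x+o(|x|)$. By Theorem~\ref{cited}(a),
$\varrho\cdot x\leq T^*(x)$ for all $x$.

Let $\phi(s)=\E\tau(\tilde\0,H_s)$. This function is nondecreasing, and
$$\phi(s)-\phi(s-h\cdot x)=\E B_s(\tilde\0,\tilde x)$$
is bounded in $s$ for each $x$. Average over $s\in[0,s_*]$ and pass to the
limit, using $|B_s(\tilde\0,\tilde x)|\leq\tilde\tau(\0,x)$. We get
$\E\varrho=\lambda h$, where $\lambda=\lim\phi(s_*)/s_*$ along our sequence.
Since $T^*(z)\geq h\cdot z$, Theorem~\ref{cited}(a) and Fatou's lemma give
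$\lambda\geq1$. For $u\in R_\nu$ we thus have $\E\varrho\cdot u\geq1$, while
$\varrho\cdot u\leq1$. So a.s.\ $\varrho$ is a supporting functional at $u$. By
Theorem~\ref{smooth}, $\varrho=h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ends}]
Fix $\nu$, and let $(z_k)$ be the geodesic from $\0$ given by
Lemma~\ref{busemann}(b). For its vertices $z$ with $z=\tilde z$,
Theorem~\ref{cited}(a) and Lemma~\ref{busemann} give
$$T^*(z)=\tau(\0,z)+o(|z|)=B(\0,z)+o(|z|)=h_\nu\cdot z+o(|z|).$$
By Lemma~\ref{regular}(c), each $z_k$ is within distance $D(z_k)=o(|z_k|)$ of
such a vertex. So the geodesic is directed in $R_\nu$.

The set of pairs $(\omega,\nu)$ for which such a geodesic exists is the
projection of a Borel set, and so is universally measurable. By Fubini's
theorem, a.s.\ there is such a geodesic for almost every unit vector $\nu$. By
Theorem~\ref{smooth}, the faces $R_\nu$ of distinct unit vectors are disjoint.
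Hence there are uncountably many infinite geodesics from $\0$. They form a
compact metrizable space, which therefore has the cardinality of the continuum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{coexist}]
For $i\geq1$ let $\nu_i=i\e_1-\e_2$ and $h_i=h_{\nu_i}$. Let $B^i$ be the
function from Lemma~\ref{busemann} for $\nu_i$. We take the $B^i$ to be
conditionally independent given $\omega$. Put
$$v_l=2\e_1+(2l+1)\e_2,\qquad x_1=\0,\qquad x_{l+1}=x_l+M_lv_l,$$
with positive integers $M_l$ to be chosen. The number $\nu_i\cdot v_l=2i-2l-1$
is positive for $l<i$ and negative for $l\geq i$, and its absolute value is at
least $|v_l|/(2i+3)$. So there are constants $c_i>0$, not depending on the
$M_l$, such that for $j\neq i$
$$h_i\cdot(x_i-x_j)\geq2c_i|x_i-x_j|,\qquad|x_i-x_j|\geq M_{\max(i,j)-1}.$$

By Lemma~\ref{busemann}(c) and stationarity there are numbers $A_i$, also not
depending on the $M_l$, such that the following holds with probability at least
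$1-\eps2^{-i}$: we have $\tau(x_i,\tilde x_i)\leq A_i$, and for all $x$,
$$B^i(\tilde x,\tilde x_i)\geq h_i\cdot(x_i-x)-c_i|x_i-x|-A_i.$$
Choose $M_l$ so that $c_iM_l>2A_i+A_j$ for all $i,j\leq l+1$. Then, with
probability at least $1-\eps$,
$$B^i(x_j,x_i)\geq c_i|x_i-x_j|-2A_i-A_j>0\quad\text{for all }i\neq j.$$
On this event, let $z$ lie on the geodesic from $x_i$ that
Lemma~\ref{busemann}(b) provides for $B^i$. For every $j\neq i$,
$$\tau(x_j,z)\geq B^i(x_j,z)=B^i(x_j,x_i)+\tau(x_i,z)>\tau(x_i,z).$$
So $z$ receives color $i$.
\end{proof}

\end{document}
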